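\documentclass[reqno,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\vdiv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Sharp non-uniqueness results for stationary flows\\ with imposed pressure or velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In three dimensions, the regularity and uniqueness theory of the stationary Navier--Stokes and magnetohydrodynamic equations in $W^{1,p}$ requires $p\ge3/2$. We show that this restriction cannot be relaxed. For every $p<3/2$, the stationary Navier--Stokes equations in a bounded domain, with imposed pressure or with imposed velocity, have infinitely many solutions in $W^{1,p}$. The force is smooth but of any size, and the fluxes through the boundary components are arbitrary. We also obtain nonzero, compactly supported, unforced steady flows in $L^q\cap H^s$ for any given $q<3$ and $s<1/2$. All these exponents are optimal. The proof cancels a Reynolds stress by a sparse multiscale sum of exact viscous flows, each made of two opposite jets.
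\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^3$ be a bounded connected open set of class $C^{2,1}$. Its boundary $\Gamma$ has components $\Gamma_0,\dots,\Gamma_I$, the exterior one being $\Gamma_0$, and outward normal $n$. We study the stationary Navier--Stokes equations
\begin{equation}\label{NS}
-\Delta u+\vdiv(u\otimes u)+\nabla\pi=f,\qquad \vdiv u=0\quad\text{in }\Omega,
\end{equation}
under two kinds of boundary conditions. The first imposes the Bernoulli pressure $P=\pi+\frac12|u|^2$ and the fluxes:
\begin{equation}\label{BP}
u\times n=0\ \text{on }\Gamma,\quad P=P_0\ \text{on }\Gamma_0,\quad P=P_0+c_i\ \text{on }\Gamma_i,\quad \int_{\Gamma_i}u\cdot n=\mathcal F_i\quad(1\le i\le I),
\end{equation}
where the constants $c_i$ are unknown. The second imposes the velocity:
\begin{equation}\label{BD}
u=a\ \text{on }\Gamma,\qquad\text{where }\int_\Gamma a\cdot n=0 .
\end{equation}

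Conditions of type \eqref{BP} were studied by Conca, Murat and Pironneau \cite{CMP}, and their $L^p$-theory is due to Amrouche and Seloula \cite{AS1,AS2}. Poirier and Seloula \cite{PS} extended this theory to the stationary magnetohydrodynamic (MHD) system, which contains \eqref{NS}--\eqref{BP} with $\mathcal F_i=0$ as the case of zero magnetic field. Their results on existence and uniqueness for small data reach $W^{1,p}$ for every $p>3/2$. The same barrier appears for all boundary conditions, because $W^{1,3/2}\subset L^3$ and $L^3$ is scale invariant. Solutions in $L^3_{\rm loc}$ with a smooth force are smooth \cite{Galdi,KK}, while the equations make sense in $L^2_{\rm loc}$. The regularity problem between these two spaces is discussed in \cite{MT}.

Counterexamples have been obtained by convex integration, following De Lellis and Sz\'ekelyhidi \cite{DS} and Buckmaster and Vicol \cite{BV}. Luo \cite{Luo} found nontrivial stationary solutions in dimensions at least four. In dimension three, Cheskidov and Luo \cite{CL} constructed periodic ones in $L^2$, and Zhao \cite{Zhao} recently obtained compactly supported ones in $L^2$, together with a density theorem. Solutions in Besov spaces of negative order are constructed in \cite{CH,Fujii}, and in \cite{QZ} for MHD. These works leave open the whole range $2<q<3$ of Lebesgue exponents. As explained in \cite{Zhao}, the usual intermittent building blocks lose their gain against the Laplacian already at $q=2$.

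A related question is Leray's problem \cite{Leray}: is \eqref{NS}, \eqref{BD} solvable when the fluxes through the $\Gamma_i$ are arbitrary? Korobkov, Pileckas and Russo \cite{KPR} solved it in $H^1$ for plane and axially symmetric flows; see also \cite{Zhang}.

In this paper we close the gap between $L^2$ and $L^3$. For every $p<3/2$, both boundary value problems are solvable in $W^{1,p}$ without any smallness or symmetry, and their solutions are never unique. The construction does not use fast oscillations. Its building block is an exact viscous flow in which two opposite jets leave a point. A copy of size $\lambda$ acts at a distance like a point stress of strength $\lambda$, and the $L^p$ norm of its gradient is of order $\lambda^{3/p-2}$. We therefore have to cancel a given stress, and all the interactions created in doing so, by copies whose sizes satisfy $\sum\lambda^\alpha<\infty$ for an arbitrarily small $\alpha>0$.

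The block is suggested by Schneider's formal analysis \cite{Sch}, in which the momentum of a round laminar jet leaving a wall decays very slowly. To prove such a statement we use Leray's contradiction argument and the Bernoulli pressure, in the tradition of Amick \cite{Amick} and of \cite{KPR}. The sparsity comes from the Strang--Fix conditions of approximation theory \cite{SF}. The use of a Reynolds stress and of its decomposition into rank-one tensors is taken from convex integration.

Section 2 states the results and Section 3 collects preliminary facts. The pair of jets is constructed in Section 4 and localized in Section 5. The main theorems are proved in Section 6.

\section{Main results}
We write $\mathcal D_\sigma(D)$ for the smooth divergence-free fields with compact support in an open set $D$. Equations are understood in the sense of distributions. All velocities below belong to $L^2$, so that $u\otimes u$ is an ordinary product.

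\begin{theorem}[Solutions in $W^{1,p}$ with $p<3/2$ for arbitrary data]\label{T1}
Let $1<p<3/2$ and $f\in L^2(\Omega)\cap C^\infty(\Omega)$. Consider either \eqref{BP}, with any $P_0\in H^{1/2}(\Gamma)$ and any $\mathcal F_1,\dots,\mathcal F_I\in\R$, or \eqref{BD}, with any $a\in H^{1/2}(\Gamma)$ of zero total flux. Then \eqref{NS} has infinitely many solutions
$$(u,P)\in W^{1,p}(\Omega)\times L^p(\Omega)$$
satisfying these boundary conditions. More precisely, there is $v_0\in H^1(\Omega)$ such that every field in $v_0+\mathcal D_\sigma(\Omega)$ is a limit in $L^1(\Omega)$ of such solutions.
\end{theorem}

Near $\Gamma$ these solutions satisfy $u\in H^1$, and $P\in W^{1,3/2}$ in the case \eqref{BP}. The boundary conditions thus hold in the sense of traces. Theorem \ref{T1} follows from a local statement: any smooth stress can be removed.

\begin{theorem}[Removal of a stress]\label{T2}
Let $D\subset\R^3$ be open, let $v\in C^\infty(D)$ be divergence free, and let $S\in C_c^\infty(D)$ be a symmetric tensor field. Let $1<p<3/2$ and $\delta>0$. There exist $w\in W^{1,p}(\R^3)\cap L^2(\R^3)$ and $\pi\in L^p(\R^3)$, compactly supported in $D$, such that $\norm{w}_{L^1}<\delta$ and
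\begin{equation}\label{loc}
-\Delta w+\vdiv(w\otimes w+v\otimes w+w\otimes v+S)+\nabla\pi=0,\qquad\vdiv w=0 .
\end{equation}
\end{theorem}

\begin{corollary}[Compactly supported steady flows]\label{C}
Let $1<p<3/2$, $2\le q<3$ and $s<1/2$. Every field in $\mathcal D_\sigma(D)$ is a limit in $L^1$ of solutions $u\in W^{1,p}\cap L^q\cap H^s(\R^3)$ of the unforced stationary Navier--Stokes equations in $\R^3$ with compact support in $D$.
\end{corollary}

\begin{remark}
(i) The exponents are optimal. If $p=3/2$, $q=3$ or $s=1/2$, the solutions belong to $L^3$ and are smooth in the interior \cite{Galdi,KK}. They then belong to $H^1$, and for zero data the energy identity gives $u=0$.

(ii) If $\mathcal F_i=0$, then $(u,0,P)$ solves the MHD system of \cite{PS}, written in conservative form, with zero magnetic source and zero divergence datum. Hence the uniqueness for small data in \cite[Theorem 2.5]{PS} fails for every $p<3/2$, even when all data vanish. We do not treat nonzero magnetic sources.

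(iii) The solutions depend on $p$. Theorem \ref{T1} answers Leray's problem in $W^{1,p}$ for each $p<3/2$, but it does not answer it in $H^1$.
\end{remark}

\section{Notations and preliminary results}
We write $B_R$ for the ball of radius $R$ centred at $0$, $\R^3_+=\{z>0\}$, and $\D v=\frac12(\nabla v+\nabla v^T)$. We fix a smooth even function $\chi$ on $\R$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. We use three standard facts.

\smallskip\noindent
(A) \emph{Iteration} \cite[Chapter V]{Gia}. If $Z\ge0$ is bounded on $[s_0,s_1]$ and $Z(s)\le\frac12Z(t)+K(t-s)^{-m}$ for all $s<t$, then $Z(s_0)\le C_mK(s_1-s_0)^{-m}$.

\smallskip\noindent
(B) \emph{Divergence equation} \cite[Chapter III]{Galdi}. In a ball or a spherical shell, a function in $C_c^\infty$ with zero mean is the divergence of a field in $C_c^\infty$, with linear bounds in all Sobolev norms. Consequently a field $g\in C_c^\infty$ orthogonal to the rigid motions is the divergence of a \emph{symmetric} tensor $R\in C_c^\infty$, with such bounds. Indeed, write $g_i=\partial_jA_{ij}$. The antisymmetric part of $A$ has zero mean, so it equals $\partial_kB_{ijk}$ with $B$ antisymmetric in $i,j$. Take $R_{ij}=\frac12(A_{ij}+A_{ji})+\partial_k(B_{ikj}+B_{jki})$.

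\smallskip\noindent
(C) \emph{Stokes problem with imposed pressure} \cite{AS1}, \cite[Section 3]{PS}. Let $V_N$ be the space of divergence-free $w\in H^1(\Omega)$ with $w\times n=0$ and zero flux through every $\Gamma_i$. On $V_N$, the norm $\norm{\curl w}_{L^2}$ is equivalent to the $H^1$ norm. There are harmonic functions $q_i\in H^2(\Omega)$, constant on each boundary component, with $\int_{\Gamma_j}\partial_nq_i=\delta_{ij}$ for $1\le i,j\le I$. For $g\in L^{3/2}(\Omega)$ and $P_0\in W^{1/3,3/2}(\Gamma)$, the equation $-\Delta w+\nabla P=g$ with the pressure conditions of \eqref{BP} has a unique solution $(w,P)\in(V_N\cap W^{2,3/2})\times W^{1,3/2}$.

\smallskip
In cylindrical coordinates $(\rho,\theta,z)$, we call a field \emph{symmetric} if $u=u_\rho(\rho,z)e_\rho+u_z(\rho,z)e_z$, with $u_\rho$ even and $u_z$ odd in $z$. Then $\curl u=\omega e_\theta$, and $\xi=\omega/\rho$ is smooth wherever $u$ is. A symmetric solution with viscosity $\nu$ and force $Fe_z$ satisfies
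\begin{gather}
\nabla P=u\times\omega e_\theta-\nu\curl(\omega e_\theta)+Fe_z,\label{bern}\\
u\cdot\nabla\xi-\nu\Delta_5\xi=-\rho^{-1}\partial_\rho F,\qquad \Delta_5=\Delta+2\rho^{-1}\partial_\rho .\label{vort}
\end{gather}
Here $\Delta_5$ is the Laplacian of $\R^5=\R^4\times\R$ acting on functions radial in $\R^4$. Where $F=0$ we also have $\nu\Delta P-u\cdot\nabla P=\nu\omega^2$, so $P$ obeys the maximum principle there.

\begin{lemma}[Polynomial local bounds]\label{moser}
Let $u$ be a smooth symmetric solution in $\{\frac12<|x|<3\}$, with $\nu=1$, $F=0$, $z\omega\ge0$ and $L^2$ norm at most $A$. For every $i\ge0$ there are absolute constants $C_i,N_i$ such that $|\nabla^iu|\le C_iA(1+A)^{N_i}$ on $\{1\le|x|\le2\}$.
\end{lemma}

\begin{proof}
Let $0\le\eta\le1$ be a cutoff in the shell depending on $|x|$, so that $\rho^{-1}|\partial_\rho\eta|\le2|\nabla\eta|$. Let $g=|\xi|^\gamma$ with $\gamma\ge1$. Multiply \eqref{vort} by $\eta^2|\xi|^{2\gamma-2}\xi$ and integrate over $\R^3$. The term $2\rho^{-1}\partial_\rho$ produces a trace on the axis which has the good sign. Hence, uniformly in $\gamma$,
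$$\int\eta^2|\nabla g|^2\le C\int g^2\big(|\nabla\eta|^2+\eta|\nabla\eta|(1+|u|)\big).$$
Since $\int g^2\eta|u|\le A\norm{\eta g}_{L^6}\norm{g}_{L^3(\supp\eta)}$, Sobolev's inequality gives
$$\norm{\eta g}_{L^6}\le C(1+A)\norm{\nabla\eta}_{L^\infty}\norm g_{L^3(\supp\eta)} .$$
Put $\Sigma_t=\{1-t<|x|<2+t\}$. Moser's iteration with $\gamma=2^j$ yields
$$\sup_{\Sigma_s}|\xi|\le C(1+A)^2(t-s)^{-2}\norm\xi_{L^3(\Sigma_t)},\qquad\tfrac18\le s<t\le\tfrac14 .$$
By interpolation, Young's inequality and (A), we get $\sup_{\Sigma_{1/8}}|\xi|\le C(1+A)^{18}(\int_{\Sigma_{1/4}}|\xi|^{1/3})^3$. The function $(\rho^2|z|)^{-1/2}$ is locally integrable and $z\xi\ge0$. With $\eta=1$ on $\Sigma_{1/4}$, H\"older's inequality therefore gives
$$\Big(\int_{\Sigma_{1/4}}|\xi|^{1/3}\Big)^3\le C\int\eta\rho^2z\xi=C\int u\cdot\curl(\eta\rho ze_\theta)\le CA .$$
Thus $\curl u$, and then $u$, is bounded by $CA(1+A)^{18}$ on a smaller shell. Repeated use of the interior Stokes estimates concludes the proof.
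\end{proof}

\section{The axisymmetric system: a pair of opposite jets}
\subsection{A priori estimate}
We drive the fluid by outward forces concentrated near the axis. The next estimate does not depend on their strength.

\begin{proposition}\label{apriori}
Let $u_n$ be smooth symmetric solutions in $\R^3$, with $\nu=1$ and forces $F_ne_z\in C_c^\infty$. Assume that
$$\norm{u_n}_{L^2(\R^3)}\le1,\qquad z\omega_n\ge0,\qquad zF_n\ge0,\qquad\supp F_n\subset\{\rho\le|z|/n\}.$$
Then for every $\sigma\in(0,1)$ there is $C$ such that $\int_{B_R}|u_n|^2\le CR^{1-\sigma}$ for all $n$ and all $R>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{moser} and scaling, $|\nabla^iu_n|\le C|x|^{-3/2-i}$ for large $|x|$. We may thus normalize the pressure to vanish at infinity. On $\{z=0\}$, \eqref{bern} gives $\partial_\rho P_n=\partial_z\omega_n\ge0$. Hence
\begin{equation}\label{plane}
P_n\le0\quad\text{on }\{z=0\}.
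\end{equation}

Suppose that $N_n=\max_{R>0}R^{\sigma-1}\int_{B_R}|u_n|^2\to\infty$ along a subsequence. The maximum is attained at some $R_n\le1$. The fields $R_n^{1+\sigma/2}N_n^{-1/2}u_n(R_nx)$ solve the equations with viscosity $\nu_n=R_n^{\sigma/2}N_n^{-1/2}\to0$. The sign conditions, the support condition and \eqref{plane} are preserved. We call these fields $u$, dropping the index, and $o(1)$ refers to $n\to\infty$. They satisfy
\begin{equation}\label{morrey}
\int_{B_1}|u|^2=1,\qquad\int_{B_R}|u|^2\le R^{1-\sigma}\quad(R>0).
\end{equation}
Along a subsequence, $u_\rho^2\,dx$ and $u_z^2\,dx$ converge weakly to measures $\mu_\rho$ and $\mu_z$. We shall reach a contradiction by proving that $\mu=\mu_\rho+\mu_z$ vanishes. Let $\mathcal O=\{\rho>0\}$. On each compact subset of $\mathcal O$ the force vanishes for large $n$.

\smallskip\noindent\textbf{First step: $\omega$ is bounded in $L^1_{\rm loc}(\mathcal O)$.}
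Let $\phi$ be smooth and supported in a compact set $K\subset\mathcal O$. The field $Y=x|x|^{-3}\int_0^{|x|}\phi(sx/|x|)s^2ds$ has divergence $\phi$ and vanishes in a cone around the axis. Moreover $|\nabla^iY|\le C_K\norm\phi_{C^i}(1+|x|)^{-2-i}$. Testing the equation with $RY(x/R)$ and using \eqref{morrey}, we obtain for each fixed $R$
\begin{equation}\label{press}
\Big|\int\pi\,\phi(x/R)\,dx\Big|\le C_K\norm\phi_{C^1}R^{1-\sigma}+o(1).
\end{equation}
Now let $\eta=\eta_0(\rho)^2\chi(z)$ with $\eta_0\in C_c^\infty(0,\infty)$. Multiplying the vertical momentum equation by $\eta$ and integrating over $\R^3_+$ gives
$$-\int_{z=0}\pi\eta=\int_{\R^3_+}\big(u_z\,u\cdot\nabla\eta+\pi\partial_z\eta+\nu u_z\Delta\eta\big)-\nu\int_{z=0}u_\rho\partial_\rho\eta .$$
The volume integral is bounded, by \eqref{morrey} and \eqref{press}. By \eqref{plane}, $-\pi\ge\frac12u_\rho^2$ on the plane, so the last term can be absorbed. Thus $\int_{z=0}u_\rho^2\eta_0^2$ is bounded. Next we integrate $\omega=\partial_zu_\rho-\partial_\rho u_z$ over $\{z>0\}$ against a nonnegative cutoff supported in $\mathcal O$. The result is bounded. Since $\omega$ is nonnegative there and odd in $z$, the claim follows.

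\smallskip\noindent\textbf{Second step: $\nu\curl(\omega e_\theta)\to0$ in $L^2_{\rm loc}(\mathcal O)$.}
We work in the $(\rho,z)$ half-plane. Let $Q_s$ be concentric squares of half-side $s$, with $Q_{3s_0}\Subset\{\rho>0\}$ and $s_0\le1$. After a cutoff, the planar curl and divergence of $u$ are bounded in $L^1$. Hence $|u|\le|x|^{-1}*g$ on $Q_{2s_0}$, with $g$ bounded in $L^1(\R^2)$. The $L^3$ norm of $|x|^{-1}$ on a line at distance $d$ from $0$ is $Cd^{-2/3}$, which is locally integrable in $d$. Therefore $\int_{s_0}^{2s_0}\norm u_{L^3(\partial Q_r)}dr\le C$.

Put $Z(s)=1+\int_{Q_s}|\nabla\xi|^2$. Multiplying \eqref{vort} by $\rho\xi$ and integrating over $Q_r$, we find
\begin{equation}\label{ens}
Z(r)\le1+C\int_{\partial Q_r}\big(|\xi||\nabla\xi|+\xi^2+\nu^{-1}|u|\xi^2\big).
\end{equation}
Given $s_0\le s<t\le2s_0$ and $d=t-s$, choose $r\in(s,t)$ such that
$$\norm\xi_{L^1(\partial Q_r)}+\norm u_{L^3(\partial Q_r)}\le C/d,\qquad\norm{\nabla\xi}^2_{L^2(\partial Q_r)}\le CZ(t)/d .$$
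The one-dimensional Gagliardo--Nirenberg inequality gives $\sup_{\partial Q_r}|\xi|\le Cd^{-1}Z(t)^{1/3}$. Interpolating with the $L^1$ bound, we deduce from \eqref{ens} that
$$Z(s)\le Cd^{-3}\big(Z(t)^{2/3}+\nu^{-1}Z(t)^{4/9}\big)\le\tfrac12Z(t)+Cd^{-9}\nu^{-9/5}.$$
By (A), $\nu^2Z(s_0)\le C\nu^{1/5}$. Together with the first step, this proves the claim.

\smallskip\noindent\textbf{Third step: $\max(P,0)\to0$ locally uniformly in $\mathcal O$.}
Fix $t>0$ and a smooth nondecreasing function $h$, with $h=0$ on $(-\infty,t]$ and $h=1$ on $[2t,\infty)$. By \eqref{plane}, $h(P)$ vanishes near the plane. We use the two potentials of a dipole placed below the plane:
$$A=\frac{\rho}{|x+e_z|^3},\qquad\vartheta=-\frac{z+1}{|x+e_z|^3},\qquad\curl(Ae_\theta)=\nabla\vartheta\quad\text{in }\R^3_+ .$$
Let $\eta\in C_c^\infty(\mathcal O)$ be axisymmetric and nonnegative. By \eqref{bern} and the second step, we have $\nabla h(P)=h'(P)\,u\times\omega e_\theta+o(1)$ in $L^2_{\rm loc}(\mathcal O)$. Integration by parts gives
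\begin{align*}
\int_{\R^3_+}h(P)\,u\cdot\nabla(\eta\vartheta)&=o(1),\\
\int_{\R^3_+}h(P)\,u\cdot\curl(\eta Ae_\theta)&=\int_{\R^3_+}\eta A\omega\big(h(P)+h'(P)|u|^2\big)+o(1).
\end{align*}
The two terms in the last integrand are nonnegative. Subtracting the identities, we obtain
$$\int_{\R^3_+}\eta A\,\omega\,h'(P)|u|^2\le C\int|u||\nabla\eta|(1+|x|)^{-2}+o(1).$$
Take $\eta=\eta_1(\rho)\chi(|x|/R)$, where $\eta_1$ is a logarithmic cutoff which vanishes near $0$ and equals $1$ outside a small disc. By \eqref{morrey}, the integral on the right is at most $CR^{-1}+C_R\norm{\nabla\eta_1}_{L^2(\R^2)}$. This can be made arbitrarily small. Hence $\int_K\omega h'(P)|u|^2\to0$ for every compact $K\subset\mathcal O\cap\{z\ge0\}$. By the first step,
$$\int_K|\nabla h(P)|\le C\Big(\int_K\omega\Big)^{1/2}\Big(\int_K\omega h'(P)|u|^2\Big)^{1/2}+o(1)\to0 .$$
By Fubini's theorem, for large $n$ any given $K$ lies in a rectangle $[\rho_1,\rho_2]\times[0,z_1]$, away from the force, on whose boundary the integral of $|\nabla h(P)|$ is less than $1$. Since $h(P)=0$ on the bottom side, $P<2t$ on the whole boundary. The maximum principle gives $P\le2t$ on $K$. As $P$ is even in $z$, the claim follows.

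\smallskip\noindent\textbf{Fourth step: $\mu$ is carried by the axis.}
For small $\delta$ and large $R$, put
$$m(\rho)=\frac\rho{1+\rho},\qquad\eta=(1-\chi(\rho/\delta))\chi(\rho/R)\chi(z/R),\qquad X=\eta m\,e_\rho .$$
The field $X$ is orthogonal to the force, so $\int(u\otimes u:\nabla X+\pi\vdiv X)=o(1)$. We have
$$\vdiv X=\eta(m'+m/\rho)+J_\delta+J_R,\qquad J_R=R^{-1}m\chi'(\rho/R)\chi(z/R),$$
where $0\le J_\delta\le C$ and $J_\delta$ is supported in $K_\delta=\{\delta\le\rho\le2\delta,\ |z|\le2R\}$. By \eqref{press}, $|\int\pi J_R|\le CR^{-\sigma}+o(1)$. The other two terms of $\vdiv X$ are nonnegative, and on their support $\pi\le-\frac12|u|^2+o(1)$ by the third step. In $\int u\otimes u:\nabla X$, the derivatives of the outer cutoffs contribute at most $CR^{-\sigma}$. Finally,
$$\tfrac12|u|^2(m'+m/\rho)-u_\rho^2m'\ge\tfrac12|u|^2(m/\rho-m')=\frac{\rho|u|^2}{2(1+\rho)^2}.$$
It follows that $\int\eta\rho(1+\rho)^{-2}d\mu\le CR^{-\sigma}+C\mu(K_\delta)$. Since $\mu$ is locally finite, $\mu(K_\delta)\to0$ as $\delta\to0$. Letting then $R\to\infty$, we get $\mu(\mathcal O)=0$. In particular $u\rightharpoonup0$ in $L^2_{\rm loc}(\R^3)$.

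\smallskip\noindent\textbf{Fifth step: $\mu=0$.}
We first show that $\mu_\rho\le\mu_z$. Let $\eta\in C_c^\infty(\R^3_+)$ be axisymmetric and nonnegative, and let $v$ be the Biot--Savart field of $\eta\omega e_\theta$. The curl and the divergence of $v-\eta u$ have fixed compact support and tend weakly to $0$ in $L^2$. Hence $v-\eta u\to0$ in $L^2(\R^3)$. We have $v=\curl(\rho\psi e_\theta)$, where $\psi=c|x|^{-3}*(\eta\xi)$ is the Newtonian potential in $\R^5$; thus $v_\rho=-\rho\partial_z\psi$. Therefore, with $c'>0$,
$$\frac12\int_{\R^3}(v_z^2-v_\rho^2)=\int_{\R^3}(v\times\curl v)\cdot ze_z=-c'\int_{\R^5}\eta\xi\,z\,\partial_z\psi\ge0 .$$
For the inequality, symmetrize the double integral and use $\eta\xi\ge0$ and $(z-z')\partial_z|x-x'|^{-3}\le0$. So $\int\eta^2d\mu_\rho\le\int\eta^2d\mu_z$. By symmetry, and because $\mu(\{0\})=0$ by \eqref{morrey}, we obtain $\mu_\rho\le\mu_z$. In other words, $\mu_z-\frac12\mu_\rho\ge\frac14\mu$.

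Now test the equation with $X=\curl(\frac12\rho\chi(\rho)b(z)e_\theta)$, where $b(z)=\chi(z/R)\arctan z$. For $\rho\le1$ we have $X=be_z-\frac12\rho b'e_\rho$, so $Fe_z\cdot X\ge0$ for large $n$. In the limit, $\int b'\,d(\mu_z-\frac12\mu_\rho)\le0$. By \eqref{morrey}, this gives
$$\int\frac{\chi(z/R)}{1+z^2}\,d\mu\le CR^{-\sigma}.$$
Hence $\mu=0$, which contradicts the equality in \eqref{morrey}.
\end{proof}

\subsection{Existence of the profile}
Let $G$ be the fundamental solution of $\Delta^2$ in $\R^3$ which is a multiple of $|x|$. For a tensor field $T$, put $\mathcal LT=(\Delta-\nabla\vdiv)\vdiv T$. This field is divergence free, and
\begin{equation}\label{Lop}
-\Delta\mathcal LT=-\vdiv\Delta^2T+\nabla(\Delta\vdiv\vdiv T).
\end{equation}

\begin{proposition}\label{profile}
There are a sign $\kappa\in\{-1,1\}$ and a solution $U\in L^2(\R^3)$ of the unforced equations \eqref{NS} in $\R^3$, smooth outside $0$, with the following properties. Put $U_\infty=\kappa\mathcal L(G\,e_z\otimes e_z)$, which is homogeneous of degree $-2$. For all $i\ge0$ and $\eps>0$,
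\begin{equation}\label{Ubounds}
|\nabla^iU|\le C_{i,\eps}|x|^{-1-i-\eps}\quad(|x|\le1),\qquad|\nabla^i(U-U_\infty)|\le C_i|x|^{-5/2-i}\quad(|x|\ge\tfrac12).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{First step: forced solutions.}
For $n\ge8$ choose a smooth axisymmetric function $F_n$, odd in $z$, with $\int zF_n=1$ and support in $\{\rho\le n^{-2},\ n^{-1}\le|z|\le2n^{-1}\}$. For $z>0$ we take it nonnegative and nonincreasing in $\rho$, so that $s_n=-\rho^{-1}\partial_\rho F_n\ge0$ there. For $z\ge0$ and $t=z/|x|$, define
$$B=|x|^{-15/4}(1+16t-2t^2),\qquad\text{so that}\quad|x|^{23/4}\Delta_5B=-\tfrac{19}{16}-19t+\tfrac{115}8t^2\le-1 .$$
Let $\mathcal X$ be the Banach space of continuous functions $\xi(\rho,z)$, odd in $z$, with norm $\sup(1+|x|)^{11/3}|\xi|$. For $\xi\in\mathcal X$, the field $\rho\xi e_\theta$ is bounded and belongs to $L^{6/5}(\R^3)$. Its Biot--Savart field $u[\xi]$ therefore lies in $L^2\cap L^\infty$ and depends continuously on $\xi$. Put
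$$N(\xi)=\norm{u[\xi]}_{L^2}+\sup_{|x|\ge1,\ z\ge0}|\xi|/B .$$
The interior div--curl estimate gives $|u[\xi]|\le CN(\xi)|x|^{-3/2}$ for $|x|\ge2$. We can thus fix $\eta_0\in(0,1)$ such that $-\Delta_5B+u[\xi]\cdot\nabla B\ge0$ for $|x|\ge2$ whenever $N(\xi)\le\eta_0$.

For such $\xi$, we solve
$$-\Delta_5\zeta+u[\xi]\cdot\nabla\zeta=s_n\ \text{ in }\{z>0\}\subset\R^5,\qquad\zeta=0\ \text{ on }\{z=0\}\text{ and at infinity},$$
by exhaustion with half-balls. The approximations are nonnegative. Testing with $(\zeta-m)_+$, $m>0$, in the measure of $\R^3$ gives $\int|\nabla(\zeta-m)_+|^2\le\int s_n(\zeta-m)_+$. Stampacchia's truncation argument then yields $\zeta\le K_n$, with $K_n$ independent of $\xi$ and of the half-ball. By comparison, $\zeta\le B\max_{|x|=2}(\zeta/B)$ for $|x|\ge2$. So the solution exists, and it is unique by the maximum principle. We extend it as an odd function of $z$.

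These bounds and local elliptic estimates show that $\xi\mapsto\zeta$ is continuous and has relatively compact range in $\mathcal X$. The supremum in $N(\zeta)$ is attained in $\{1\le|x|\le2\}$, so $N(\zeta)$ is also continuous in $\xi$. We apply Schauder's theorem to the map $\xi\mapsto\min(1,\eta_0/N(\zeta))\,\zeta$ on the closed convex set
$$\{\xi\in\mathcal X:\ N(\xi)\le\eta_0,\quad0\le\xi\le K_n\text{ for }z>0\}.$$
It gives a fixed point $\xi_n=t_n\zeta$ with $0<t_n\le1$, and $N(\xi_n)=\eta_0$ if $t_n<1$. By \eqref{vort}, $u_n=u[\xi_n]$ solves the Navier--Stokes equations with force $t_nF_ne_z$. It is smooth by elliptic regularity.

\smallskip\noindent\textbf{Second step: passage to the limit.}
Proposition \ref{apriori} applies to $u_n$. Choose $X\in\mathcal D_\sigma(B_4)$ equal to $ze_z-\frac12\rho e_\rho$ in $B_3$. Testing with $X(nx)/n$ gives
$$t_n\le Cn^{-1/2}+C\int_{B_{4/n}}|u_n|^2\to0 .$$
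Hence $N(\xi_n)=\eta_0$ for large $n$. Also $t_nF_n\to0$ in distributions, because $F_n$ is odd and $\int|zF_n|=1$.

By Lemma \ref{moser}, a subsequence converges to a field $U$ in $C^\infty_{\rm loc}(\R^3\setminus\{0\})$. The curl and the divergence of $(1-\chi(|x|))u_n$ are bounded by $C(1+|x|)^{-11/4}$, so $|u_n|\le C|x|^{-7/4}$ for $|x|\ge2$. With Proposition \ref{apriori}, this gives $u_n\to U$ in $L^2(\R^3)$. Thus $U$ solves the unforced equations in all of $\R^3$. It is not zero, since otherwise $N(\xi_n)\to0$. The first bound in \eqref{Ubounds} follows from Lemma \ref{moser}, rescaled, and from Proposition \ref{apriori} with $\sigma$ small.

\smallskip\noindent\textbf{Third step: the far field.}
By \eqref{Lop} and Liouville's theorem, $U$ is the convolution of $U\otimes U$ with the kernel $\mathcal LG$, which is homogeneous of degree $-2$. From $U\in L^2$ and $U=O(|x|^{-7/4})$ we first get $U=O(|x|^{-2})$. Lemma \ref{moser} gives $\nabla^iU=O(|x|^{-2-i})$. Expanding the kernel, we then get
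$$U=\mathcal L(GM)+O(|x|^{-3}\log|x|),\qquad M=\int U\otimes U .$$
The interior Stokes estimates give the corresponding bounds for the derivatives. By symmetry $M=\kappa\,e_z\otimes e_z+\kappa'\,\mathrm{Id}$ for some real $\kappa,\kappa'$, and $\mathcal L(G\,\mathrm{Id})=0$.

It remains to prove that $\kappa\ne0$; a rescaling of $U$ then gives $|\kappa|=1$. If $\kappa=0$, the function $\xi$ associated with $U$ is $O(|x|^{-9/2})$. It does not vanish identically, since a curl-free and divergence-free field in $L^2(\R^3)$ is zero. By the strong maximum principle and Hopf's lemma, $\xi\ge c_Rz$ on each hemisphere $\{|x|=R,\ z\ge0\}$, with $c_R>0$. Now $\underline\xi=z|x|^{-21/4}$ satisfies $\Delta_5\underline\xi=\frac{21}{16}|x|^{-2}\underline\xi$. Moreover $|U\cdot\nabla\underline\xi|\le C|x|^{-3}\underline\xi$ for $z>0$, because $|U_z|\le Cz|x|^{-3}$. So $\underline\xi$ is a subsolution for large $|x|$, and $\xi\ge c\,\underline\xi$ there. On the axis this contradicts $\xi=O(|x|^{-9/2})$.
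\end{proof}

\section{The linearized system: localization of the profile}
Cutting off the far field $U_\infty$ turns a point stress into a smooth one. We choose the cutoff so that the lattice translates of this smooth stress reproduce polynomials.

\begin{lemma}\label{SFlemma}
For every $k\ge1$ there is a compactly supported function $\Phi$, with $\Phi-G\in C^\infty(\R^3)$, such that $\varphi=\delta_0-\Delta^2\Phi$ belongs to $C_c^\infty(\R^3)$ and
\begin{equation}\label{repro}
\sum_{m\in\Z^3}q(m)\varphi(x-m)=q(x)\quad\text{for every polynomial $q$ of degree at most $k$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi_0$ be a Schwartz function whose Fourier transform equals $1$ near $0$ and is supported in a small ball. By Poisson's formula it satisfies \eqref{repro}. The function $\Phi_0=\Delta^{-2}(\delta_0-\varphi_0)$ has a smooth Fourier transform, which is a symbol of order $-4$. Hence $s=(1-\chi(|x|))\Phi_0$ is a Schwartz function.

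Using a periodic partition of unity, write $s=\sum_{j\in\Z^3}s_j(\cdot-j)$. Here the $s_j$ are supported in a fixed cube and decay rapidly in $j$, with all their derivatives. Let $L_i$, $i\in\{0,\dots,k\}^3$, be the Lagrange interpolation polynomials of this grid, and put
$$\tilde s=\sum_j\sum_iL_i(j)\,s_j(\cdot-i)\in C_c^\infty(\R^3).$$
Since $\sum_iL_i(j)q(m-i)=q(m-j)$, we have $\sum_mq(m)(s-\tilde s)(x-m)=0$. Take $\Phi=\Phi_0-s+\tilde s$, which has compact support. Then $\varphi=\varphi_0+\Delta^2(s-\tilde s)$ is smooth and satisfies \eqref{repro}. Finally $\Delta^2(\Phi-G)=-\varphi$, so $\Phi-G$ is smooth.
\end{proof}

Fix $k$ and $\eps\in(0,\frac12)$. Put $\varphi_\ell=\ell^{-3}\varphi(\cdot/\ell)$ and $\Theta(t)=\min(t,t^\eps)$. Let $C_0\ge3$ be such that $\supp\Phi\subset B_{C_0}$.

\begin{lemma}[Building block]\label{block}
Let $0<\lambda\le\ell$, $y\in\R^3$ and $|e|=1$. There are a divergence-free field $w$, a symmetric tensor $R$ and a distribution $\pi$, supported in $B(y,C_0\ell)$ and smooth outside $y$, such that
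\begin{equation}\label{blockeq}
-\Delta w+\vdiv(w\otimes w)+\nabla\pi=\vdiv\big(\kappa\lambda\varphi_\ell(\cdot-y)\,e\otimes e+R\big).
\end{equation}
For $r=|x-y|$ and $i\le k$, and with $C$ independent of $\lambda,\ell,y,e$,
\begin{equation}\label{blockest}
|\nabla^iw|\le Cr^{-1-i}\Theta(\lambda/r),\qquad|\nabla^iR|\le C\ell^{-1}(\lambda/\ell)^{1/2}\,r^{-1-i}\Theta(\lambda/r).
\end{equation}
\end{lemma}

\begin{proof}
By scaling and rigid motions, we may assume that $\ell=1$, $y=0$ and $e=e_z$. Write $E=e\otimes e$ and $\chi=\chi(|x|)$, and put
$$U_\lambda=\lambda^{-1}U(\cdot/\lambda),\qquad Z=U_\lambda-\lambda U_\infty,\qquad V=\kappa\mathcal L(\Phi E).$$
By \eqref{Lop}, $-\Delta V=\kappa\vdiv((\varphi-\delta_0)E)$ up to the gradient of a distribution supported in $B_{C_0}$. In the same way,
$$-\Delta Z+\vdiv(U_\lambda\otimes U_\lambda)+\nabla\pi_Z=\kappa\lambda\vdiv(\delta_0E).$$
On the shell $\Sigma=\{\frac12<|x|<3\}$, \eqref{Ubounds} shows that $Z$ is $O(\lambda^{3/2})$ with all its derivatives. After adding a constant, the same holds for $\pi_Z$. By (B), there is $Z'\in C_c^\infty(\Sigma)$, also $O(\lambda^{3/2})$, such that $\chi Z+Z'$ is divergence free. Then
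$$-\Delta(\chi Z+Z')+\vdiv(\chi U_\lambda\otimes U_\lambda)+\nabla(\chi\pi_Z)=\kappa\lambda\vdiv(\delta_0E)+g,$$
where $g\in C_c^\infty(\Sigma)$ is $O(\lambda^{3/2})$. Every other term of this identity is the divergence of a compactly supported symmetric tensor distribution. Hence $g$ is orthogonal to the rigid motions. By (B), $g=\vdiv R'$ with $R'\in C_c^\infty(\Sigma)$ symmetric and $O(\lambda^{3/2})$.

Now \eqref{blockeq} holds with
$$w=\lambda V+\chi Z+Z',\qquad R=R'+w\otimes w-\chi U_\lambda\otimes U_\lambda .$$
For $|x|\ge\frac12$ we have $w=O(\lambda)$ and $R=O(\lambda^{3/2})$, with all derivatives. For $|x|<\frac12$ we have $w=U_\lambda+\lambda(V-U_\infty)$ and $R=w\otimes w-U_\lambda\otimes U_\lambda$. Since $V-U_\infty$ is smooth, \eqref{blockest} follows from \eqref{Ubounds}.
\end{proof}

\section{The nonlinear system: $L^p$-theory, $p<3/2$}
\subsection{Removal of a stress}
\begin{proof}[Proof of Theorem \ref{T2}]
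Let $p^*=3p/(3-p)$. Since $p^*/2\to3/2$ as $p\to3/2$, it suffices to treat $6/5<p<3/2$ and to obtain $\pi\in L^{p^*/2}$. Put
$$\alpha=\frac3p-2\in\Big(0,\frac12\Big),\qquad\tau=\frac\alpha{100},\qquad\eps=3\tau^2,$$
and fix an integer $k\ge3/\alpha$. We use Section 5 with these $k$ and $\eps$. We shall choose a large integer $L\ge\max(7,C_0)$, and then a small $\ell_0$ depending on everything else. Put $\ell_n=\ell_0L^{-n}$. The constants $C_1,C_2\ge1$ do not depend on $L$ or $\ell_0$. The constants $C$ may depend on $L$, but not on $\ell_0$. We measure a tensor field at scale $\ell_n$ by
$$[T]_n(x)=\max_{0\le i\le k}\ell_n^{2+i}|\nabla^iT(x)| .$$

\noindent\textbf{First step: placing the blocks.}
Let $e^1,\dots,e^6$ be the unit vectors $(e_a\pm e_b)/\sqrt2$, $1\le a<b\le3$, where $(e_a)$ is the canonical basis. The tensors $E_j=e^j\otimes e^j$ form a basis of the symmetric matrices, and $\sum E_j=2\,\mathrm{Id}$. For $n\ge1$ and $1\le j\le6$, the points of $\ell_n\Z^3+j\ell_{n+1}e_1$ are called the \emph{sites of level $n$ and type $j$}. All sites are distinct, and those of level at most $n$ belong to $\ell_{n+1}\Z^3$.

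We construct by induction symmetric tensors $T_n\in C_c^\infty$ such that
\begin{equation}\label{ind}
[T_n]_n\le\ell_n^\tau\quad\text{in }\R^3 .
\end{equation}
This holds for $T_0=S$ if $\ell_0$ is small. Suppose that the construction is done up to level $n-1$. Put
$$t_n(x)=\sup_{B(x,3\ell_{n-1})}[T_{n-1}]_{n-1}.$$
Mollify the function $x\mapsto\sup_{B(x,\ell_{n-1})}|T_{n-1}|$ at scale $\ell_{n-1}$ and multiply it by a large absolute constant. This gives $\varrho_n\in C_c^\infty$ such that
$$\varrho_n\mathrm{Id}-\kappa T_{n-1}=\sum_{j=1}^6\gamma_jE_j\qquad\text{with }\gamma_j\ge0 .$$
On $B(x,\ell_{n-1})$, the quantities $[\gamma_j]_{n-1}$ are bounded by $t_n(x)$ times a constant depending only on $k$.

We must not place new blocks where an older one is too strong. A site $y$ of level $n$ is called \emph{forbidden} if there is a site $y'$ of lower level with
\begin{equation}\label{forb}
\lambda_{y'}\ge\ell_n^{1+2\eps}\qquad\text{and}\qquad|y-y'|\le\ell_n^{1-2\eps}.
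\end{equation}
For a site $y$ of level $n$ and type $j$, set $\lambda_y=0$ if $y$ is forbidden, and $\lambda_y=\ell_n^3\gamma_j(y)$ otherwise. Only finitely many of these numbers are nonzero. Define
$$T_n'=\kappa\sum_{j=1}^6\Big(\sum_{y\text{ of level $n$ and type }j}\lambda_y\varphi_{\ell_n}(\cdot-y)-\gamma_j\Big)E_j .$$
In all cases we have
\begin{equation}\label{rough}
[T_n']_n\le C_1L^{-2}t_n,\qquad\lambda_y\le C_1L^{-2}\ell_n\,t_n(y).
\end{equation}
If no forbidden site of level $n$ lies in $B(x,C_0\ell_n)$, we can do better. Subtract from $\gamma_j$ its Taylor polynomial of degree $k-1$ at $x$ and use \eqref{repro}. This gives
\begin{equation}\label{fine}
[T_n']_n(x)\le C_1L^{-2-k}t_n(x).
\end{equation}
We require $C_1L^{\tau-2}\le\frac12$. Then \eqref{ind} at level $n-1$ and \eqref{rough} give
\begin{equation}\label{small}
[T_n']_n\le\tfrac12\ell_n^\tau,\qquad\lambda_y\le\ell_n^{1+\tau}.
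\end{equation}
At each site with $\lambda_y>0$ we place the block $(w_y,R_y)$ of Lemma \ref{block}, with parameters $\lambda_y,\ell_n,y,e^j$. At level $n$ the supports grow by at most $C\ell_{n-1}$. For small $\ell_0$ they all remain in a fixed compact set $K\subset D$, and $\norm v_{C^k(K)}\le\ell_0^{\eps-1}$.

\smallskip\noindent\textbf{Second step: the interactions.}
Enumerate the blocks in order of increasing level, and write $y'\prec y$ if $y'$ comes before $y$. The error created by the block $y$ is
$$Q_y=R_y+w_y\otimes v_y+v_y\otimes w_y,\qquad v_y=v+\sum_{y'\prec y}w_{y'}.$$
Let $y$ have level $n$. Write $\ell=\ell_n$, $\lambda=\lambda_y$ and $d=\dist(x,\ell_{n+1}\Z^3)$. We claim that
\begin{equation}\label{Qest}
d^{2+i}|\nabla^iQ_y(x)|\le C\ell^{\tau^2}\min(\lambda/\ell,\,d^\tau),\qquad i\le k .
\end{equation}

The tensor $Q_y$ is supported in $B(y,C_0\ell)$, and at most $Cn$ earlier blocks meet this ball. Since $y$ is not forbidden, and by \eqref{small} for the blocks of level $n$, each of them satisfies
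$$|y-y'|>\ell^{1-2\eps}\qquad\text{or}\qquad\lambda_{y'}\le\ell^{1+2\eps}.$$
In the first case, \eqref{blockest} gives $\ell^i|\nabla^iw_{y'}|\le C\ell^{-(1-2\eps)(1+\eps)}\le C\ell^{\eps-1}$ on the ball. In the second case the bound $C\ell^{\eps-1}$ also holds at $x$, unless $y'$ is the point of $\ell_{n+1}\Z^3$ nearest to $x$. Moreover $\ell^{-1}(\lambda/\ell)^{1/2}\le\ell^{\eps-1}$ by \eqref{small}. Therefore the left side of \eqref{Qest} is at most
$$
\begin{cases}
Cn\ell^{\eps-1}d\,\Theta(\lambda/d)&\text{if the nearest lattice point is }y,\\[2pt]
C\lambda\ell^{-2}\big(n\ell^{\eps-1}d^2+d\,\Theta(\ell^{1+2\eps}/d)\big)&\text{otherwise}.
\end{cases}
$$
Using $\Theta(t)\le t$ and $d\le\ell$, both expressions are at most $Cn\ell^\eps\lambda/\ell$. Using instead $\Theta(t)\le t^{1-\tau}$ and $\lambda\le\ell^{1+\tau}$, both are at most $Cn\ell^{\eps-\tau^2}d^\tau$. Since $n\le\log(1/\ell)$ and $\eps=3\tau^2$, \eqref{Qest} follows.

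We split $Q_y$ according to the size of $d$. Put $Q_{y,n}=(1-\chi(d/\ell_{n+2}))Q_y$, and
$$Q_{y,m}=\big(\chi(d/\ell_{m+1})-\chi(d/\ell_{m+2})\big)Q_y\qquad(m>n).$$
Each $Q_{y,m}$ is smooth, and its support is covered by at most $C$ balls of radius $\ell_m$. On this support $d$ is comparable to $\ell_m$, so
\begin{equation}\label{piece}
[Q_{y,m}]_m\le C\ell_n^{\tau^2}\min(\lambda_y/\ell_n,\,\ell_m^\tau).
\end{equation}
Each piece is put back into the construction when its own scale is reached. That is, we define
$$T_n=T_n'+\sum_{y\text{ of level}\,\le n}Q_{y,n}.$$
At a given point, at most $C$ sites of each level contribute to this sum. By \eqref{small} and \eqref{piece}, we have $[T_n]_n\le(\frac12+C\ell_0^{\tau^2})\ell_n^\tau$. This proves \eqref{ind} for small $\ell_0$ and completes the induction.

Let $w^n$ be the sum of the blocks of level at most $n$. The main terms in \eqref{blockeq} for the blocks of level $n$ add up to $T_n'-T_{n-1}+\kappa\varrho_n\mathrm{Id}$. Hence, by induction,
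\begin{equation}\label{partial}
-\Delta w^n+\vdiv(w^n\otimes w^n+v\otimes w^n+w^n\otimes v+S)+\nabla\pi^n=\vdiv\Big(T_n+\sum_{y\text{ of level}\,\le n}\ \sum_{m>n}Q_{y,m}\Big),
\end{equation}
where $\pi^n$ is supported in $K$.

\smallskip\noindent\textbf{Third step: sparsity.}
Let $\beta\in\{\alpha,1\}$. With $J$ running over the cubes of the grid of mesh $\ell_n$, put
$$\mathcal N_n=\sum_J\big(\ell_n\sup_J[T_n]_n\big)^\beta,\qquad\Lambda_n=\sum_{y\text{ of level }n}\lambda_y^\beta .$$
These sums are finite. Counting neighbouring cubes gives $\sum_J(\ell_n\sup_Jt_n)^\beta\le C_2L^{3-\beta}\mathcal N_{n-1}$. By \eqref{rough}, it follows that
\begin{equation}\label{LN}
\Lambda_n\le C\mathcal N_{n-1}.
\end{equation}
Since $t\mapsto t^\beta$ is subadditive, we can bound $\mathcal N_n$ by three contributions.

\emph{(i) The tensor $T_n'$ on the cubes where \eqref{fine} holds.} As $k\beta\ge3$, it contributes at most
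$$C_1C_2L^{3-(3+k)\beta}\mathcal N_{n-1}\le C_1C_2L^{-3\alpha}\mathcal N_{n-1}\le\tfrac14\mathcal N_{n-1}.$$
The last inequality is our final condition on $L$.

\emph{(ii) The tensor $T_n'$ on the other cubes.} Each of them is within $C_0\ell_n$ of a forbidden site. A site $y'$ as in \eqref{forb} accounts for at most $C\ell_n^{-6\eps}$ such cubes. By \eqref{small} and \eqref{forb}, their contribution is at most
$$C\ell_n^{(1+\tau)\beta-6\eps}\le C\lambda_{y'}^\beta\,\ell_n^{(\tau-2\eps)\beta-6\eps}\le C\lambda_{y'}^\beta\,\ell_n^{\tau^2}.$$
Here we used $\beta\ge100\tau$ and $\eps=3\tau^2$.

\emph{(iii) The pieces $Q_{y,n}$.} If $y$ has level $n'\le n$, then by \eqref{piece} its piece contributes at most $C\ell_{n'}^{\beta\tau^2}(\ell_n/\ell_{n'})^\beta\lambda_y^\beta$.

We sum over $1\le n\le N$. For a fixed site, the bounds in (ii) and (iii) form geometric series in $n$. With \eqref{LN}, we obtain for small $\ell_0$
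$$\sum_{n=1}^N\mathcal N_n\le\frac14\sum_{n=0}^{N-1}\mathcal N_n+C\ell_0^{\alpha\tau^2}\sum_{n=1}^N\Lambda_n\le\frac12\sum_{n=0}^{N-1}\mathcal N_n .$$
Consequently
\begin{equation}\label{sparse}
\sum_{n\ge0}\mathcal N_n+\sum_y\lambda_y^\beta\le C\mathcal N_0<\infty,\qquad\beta\in\{\alpha,1\}.
\end{equation}

\noindent\textbf{Fourth step: convergence.}
Since $p>1$ and $\eps<\alpha$, \eqref{blockest} gives
$$\norm{\nabla w_y}_{L^p}\le C\lambda_y^{3/p-2}=C\lambda_y^\alpha,\qquad\norm{w_y}_{L^1}\le C\ell_0\lambda_y .$$
By \eqref{sparse} with $\beta=\alpha$, the series $w=\sum w_y$ converges in $W^{1,p}$, hence in $L^{p^*}$ and in $L^2$.

Now take $\beta=1$. Then $\mathcal N_0$ is bounded independently of $\ell_0$. So $\norm w_{L^1}\le C\ell_0<\delta$ for small $\ell_0$. Moreover $\norm{T_n}_{L^1}\le\mathcal N_n\to0$, and $\sum_{y,m}\norm{Q_{y,m}}_{L^1}\le C\sum_y\lambda_y<\infty$ by \eqref{piece}. The tensor on the right of \eqref{partial} therefore tends to $0$ in $L^1$. Taking the divergence of \eqref{partial}, we see that $\pi^n$ converges in distributions to
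$$\pi=(-\Delta)^{-1}\vdiv\vdiv(w\otimes w+v\otimes w+w\otimes v+S).$$
Thus $\pi$ is supported in $K$, and $\pi\in L^{p^*/2}$ by the Calder\'on--Zygmund theorem. Passing to the limit in \eqref{partial} gives \eqref{loc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Given $v\in\mathcal D_\sigma(D)$, apply Theorem \ref{T2} with $S=v\otimes v-2\D v$, and take $u=v+w$. If the exponent is chosen close enough to $3/2$, Sobolev's embeddings give $u\in W^{1,p}\cap L^q\cap H^s$.
\end{proof}

\subsection{The boundary value problems}
\begin{proof}[Proof of Theorem \ref{T1}]
We first solve the problem with a much larger viscosity in the interior. In the case \eqref{BP}, let $V=V_N$ and $A=\sum\mathcal F_i\nabla q_i$. In the case \eqref{BD}, let $V$ be the space of divergence-free fields in $H_0^1(\Omega)$, let $A\in H^1(\Omega)$ be a divergence-free extension of $a$, and put $P_0=0$. For $M\ge1$, let $\eta_M\in C_c^\infty(\Omega)$ be nonnegative and equal to $1$ where $\dist(x,\Gamma)\ge1/M$. We equip $V$ with the equivalent norm
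$$\norm w_M^2=\int_\Omega|\curl w|^2+M\int_\Omega\eta_M|\D w|^2 .$$

For large $M$ we have $\norm A_{L^6}\norm w_{L^3}\le\frac12\norm w_M$ on $V$. Otherwise, the compactness of $H^1\subset L^3$ would give a nonzero rigid motion $w\in V$. But $w\times n=0$ implies $\int_\Omega\curl w=0$. So $w$ is constant and everywhere normal to $\Gamma$, which forces $w=0$.

Fix such an $M$. We look for $v_0=A+w$, with $w\in V$, such that for all $\phi\in V$
$$\int_\Omega\curl v_0\cdot\curl\phi+M\int_\Omega\eta_M\D v_0:\D\phi+\int_\Omega(\curl v_0\times v_0)\cdot\phi=\int_\Omega f\cdot\phi-\int_\Gamma P_0\,\phi\cdot n .$$
For $\phi=w$, the nonlinear term equals $\int(\curl v_0\times A)\cdot w$. Its absolute value is at most $\frac12\norm w_M^2+C\norm w_M$. This gives an a priori bound, and Galerkin's method yields a solution. In $\Omega$ it solves the Navier--Stokes equations with the smooth positive viscosity $1+\frac M2\eta_M$. By interior elliptic regularity, $v_0\in C^\infty(\Omega)$.

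Hence $S_0=M\eta_M\D v_0$ belongs to $C_c^\infty(\Omega)$, and $v_0$ solves \eqref{NS} with force $f+\vdiv S_0$ and a pressure in $L^2(\Omega)$. In the case \eqref{BP}, $w$ is the variational solution of the Stokes problem (C) with $g=f+\vdiv S_0-\curl v_0\times v_0\in L^{3/2}$. Its Bernoulli pressure therefore belongs to $W^{1,3/2}(\Omega)$ and satisfies \eqref{BP}.

Let $\phi\in\mathcal D_\sigma(\Omega)$ and $v=v_0+\phi$. With the same kinematic pressure, $v$ solves \eqref{NS} with force $f+\vdiv S$, where
$$S=S_0-2\D\phi+\phi\otimes\phi+v_0\otimes\phi+\phi\otimes v_0\in C_c^\infty(\Omega).$$
Apply Theorem \ref{T2} with $D=\Omega$, any $\delta>0$, and an exponent $\tilde p\in[p,3/2)$ such that $\tilde p^{\,*}\ge2p$. Adding the resulting velocity and pressure to those of $v$, we obtain a solution $(u,P)\in W^{1,p}(\Omega)\times L^p(\Omega)$ of \eqref{NS} with force $f$. Near $\Gamma$ it coincides with $v_0$ and its pressure, so it satisfies the boundary conditions. Finally $\norm{u-v_0-\phi}_{L^1}<\delta$.
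\end{proof}

\begin{thebibliography}{99}
\bibitem{Amick} C. J. Amick, Existence of solutions to the nonhomogeneous steady Navier--Stokes equations, \emph{Indiana Univ. Math. J.} 33 (1984), 817--830.
\bibitem{AS1} C. Amrouche and N. Seloula, $L^p$-theory for vector potentials and Sobolev's inequalities for vector fields: application to the Stokes equations with pressure boundary conditions, \emph{Math. Models Methods Appl. Sci.} 23 (2013), 37--92.
\bibitem{AS2} C. Amrouche and N. Seloula, $L^p$-theory for the Navier--Stokes equations with pressure boundary conditions, \emph{Discrete Contin. Dyn. Syst. Ser. S} 6 (2013), 1113--1137.
\bibitem{BV} T. Buckmaster and V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019), 101--144.
\bibitem{CH} A. Cheskidov and H. Hou, On non-uniqueness of mild solutions and stationary singular solutions to the Navier--Stokes equations, arXiv:2603.03666.
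\bibitem{CL} A. Cheskidov and X. Luo, Stationary and discontinuous weak solutions of the Navier--Stokes equations, arXiv:1901.07485.
\bibitem{CMP} C. Conca, F. Murat and O. Pironneau, The Stokes and Navier--Stokes equations with boundary conditions involving the pressure, \emph{Japan. J. Math.} 20 (1994), 279--318.
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, \emph{Invent. Math.} 193 (2013), 377--407.
\bibitem{Fujii} M. Fujii, Sharp non-uniqueness for the Navier--Stokes equations in scaling critical spaces, arXiv:2602.19846.
\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.
\bibitem{Gia} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.
\bibitem{KK} H. Kim and H. Kozono, A removable isolated singularity theorem for the stationary Navier--Stokes equations, \emph{J. Differential Equations} 220 (2006), 68--84.
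\bibitem{KPR} M. V. Korobkov, K. Pileckas and R. Russo, Solution of Leray's problem for stationary Navier--Stokes equations in plane and axially symmetric spatial domains, \emph{Ann. of Math.} 181 (2015), 769--807.
\bibitem{Leray} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, \emph{J. Math. Pures Appl.} 12 (1933), 1--82.
\bibitem{Luo} X. Luo, Stationary solutions and nonuniqueness of weak solutions for the Navier--Stokes equations in high dimensions, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 701--747.
\bibitem{MT} H. Miura and T.-P. Tsai, Point singularities of 3D stationary Navier--Stokes flows, \emph{J. Math. Fluid Mech.} 14 (2012), 33--41.
\bibitem{PS} J. Poirier and N. Seloula, Regularity results for a model in magnetohydrodynamics with imposed pressure, arXiv preprint, January 2023.
\bibitem{QZ} P. Qu and M. Zhang, Non-uniqueness of weak solutions to the 3-D stationary MHD equations in Besov space with negative regularity index, arXiv:2606.16141.
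\bibitem{Sch} W. Schneider, Decay of momentum flux in submerged jets, \emph{J. Fluid Mech.} 154 (1985), 91--110.
\bibitem{SF} G. Strang and G. Fix, A Fourier analysis of the finite element variational method, in \emph{Constructive Aspects of Functional Analysis}, Cremonese, Rome, 1973, 793--840.
\bibitem{Zhang} Z. Zhang, Leray's problem for the stationary Navier--Stokes equations with low-regularity data in planar and three-dimensional axisymmetric Lipschitz domains, arXiv:2611.29707.
\bibitem{Zhao} X. Zhao, Compactly supported finite-energy stationary solutions of the three-dimensional Navier--Stokes equations, arXiv:2608.17383.
\end{thebibliography}
\end{document}
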